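# Integral cleanness of cuspidal local systems and Mautner's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a cuspidal local system on a semisimple group is clean over the ℓ-adic integers, and hence modulo ℓ, whenever its stalk is a projective module for the component group of the centralizer. The ground field has arbitrary characteristic, the group may be disconnected, and the proof uses no classification of cuspidal local systems. Mautner's cleanness conjecture follows. For simply connected groups we also determine exactly the primes ℓ for which a given cuspidal local system is integrally clean.

## 1. Introduction

### 1.1. Setting

Let $k$ be an algebraically closed field of characteristic $p\ge0$, and let $\ell\ne p$ be a prime. Let $\mathbb K$ be a finite extension of $\mathbb Q_\ell$, with ring of integers $\mathbb O$, uniformizer $\varpi$ and residue field $\mathbb F$. The coefficient ring $\Lambda$ is one of $\mathbb K,\mathbb O,\mathbb F$.

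Let $\tilde G$ be a linear algebraic group over $k$ whose identity component $G$ is semisimple, and let $X$ be a connected component of $\tilde G$. The main case is $X=G$. A *class* is an orbit of $G$ acting on $X$ by conjugation. For $x\in X$ let $G_x$ be the stabilizer, and put $A(x)=G_x/G_x^\circ$.

Local systems on a class $C\ni x$ are always $G$-equivariant, so they correspond to finitely generated $\Lambda[A(x)]$-modules. Write $j:C\to\overline C$ for the inclusion. All sheaf functors are derived.

A local system $\mathcal L$ on $C$ is **clean** if $j_!\mathcal L\to j_*\mathcal L$ is an isomorphism. Its intersection complex is then its extension by zero.

Following Lusztig [L1, L3], $\mathcal L$ is **cuspidal** if
$$H_c^{\dim C-\dim L\cdot y}(C\cap yU,\mathcal L)=0$$
for every proper parabolic subgroup $P=LU$ of $G$ and every $y\in X$ normalizing $P$ and $L$. Here $L\cdot y$ is the $L$-conjugacy class of $y$.

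### 1.2. Previous results

**Coefficients of characteristic zero.** For $X=G$, Lusztig [L2] proved that cuspidal local systems are clean, under restrictions on $p$ in exceptional types. Shoji [Sh] weakened the restrictions. Ostrik [Os] proved cleanness in all but two cases, which occur in types $F_4$ and $E_8$ with $p=2$. Lusztig [L5] settled those two, partly by computer calculations. These proofs depend on the classification of cuspidal local systems. For results on disconnected groups, see [L4, §46].

**Modular coefficients.** A prime $\ell$ is *rather good* for a complex connected reductive group $G$ if it is good and does not divide $|Z(G)/Z(G)^\circ|$. Mautner conjectured that, for such $\ell$, the reduction modulo $\ell$ of any cuspidal pair on the nilpotent cone is clean [AHJR, Conjecture 1.2].

Achar, Henderson, Juteau and Riche proved this when $\ell$ does not divide the order of the Weyl group, and also in types $A$, $B_4$, $C_3$, $D_5$ and the exceptional types [AHJR, Theorem 1.3]. The conjecture is recorded as open for the remaining classical groups in [AC], and I know of no later proof.

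### 1.3. Results

**Theorem A.** *Let $p$ and $\ell\ne p$ be arbitrary, let $C\subset X$ be a class, and let $x\in C$.*

1. *Every cuspidal $\mathbb K$-local system on $C$ is clean.*
2. *Let $\mathcal L$ be an $\mathbb O$-local system on $C$ such that $\mathcal L_{\mathbb K}$ is cuspidal and $\mathcal L_x$ is projective over $\mathbb O[A(x)]$. Then $\mathcal L$ and $\mathcal L_{\mathbb F}$ are clean.*
3. *Every cuspidal $\mathbb F$-local system on $C$ whose stalk is projective over $\mathbb F[A(x)]$ is clean.*

Parts (2) and (3) are the main new assertions. For $X=G$, part (1) is the theorem of Lusztig, Shoji and Ostrik, and only its proof is new. No part of the proof of Theorem A uses a case analysis.

If $\ell\nmid|A(x)|$, every $\mathbb O[A(x)]$-lattice is projective. This gives the next result.

**Corollary B.** *Mautner's cleanness conjecture holds for every complex connected reductive group.*

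For simply connected groups the hypothesis cannot be weakened.

**Theorem C.** *Let $X=G$ be simply connected. Let $\mathcal L$ be a torsion-free $\mathbb O$-local system on the class of $x$, with $\mathcal L_{\mathbb K}$ absolutely irreducible and cuspidal. Then*
$$\mathcal L\text{ is clean}\iff\mathcal L_{\mathbb F}\text{ is clean}\iff \ell\nmid|A(x)|.$$

The necessity of $\ell\nmid|A(x)|$ is the only assertion in this paper whose proof uses the classification. In the two cases left open in [Os], $p=2$ and $A(x)$ is dihedral of order 8. Those two local systems are therefore integrally clean for every $\ell\neq p$.

### 1.4. Method and credit

The main tool is a duality formula, Theorem 3.1, for complexes killed by all parabolic restrictions. It holds for all coefficients. It implies that $\mathcal L$ is clean as soon as $j_!\mathcal L$ is killed by all parabolic restrictions. Over $\mathbb K$ this last property follows from the decomposition theorem. Over $\mathbb O$ we use the duality formula a second time. It shows that the obstruction to cleanness lies in a torsion complex concentrated in one degree, and we then show that this complex has Euler characteristic zero.

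Several ideas come from elsewhere.

- Comparing the $!$- and $*$-direct images under the diagonal of a stack is the idea behind the pseudo-identity functor of Drinfeld and Gaitsgory. Gaitsgory and Yom Din [GY] relate that functor to Serre duality. Yom Din [Y] studies it for D-modules on $G/G$, using the wonderful compactification.
- The degeneration in Lemma 3.2 is the interpolation of [DG].
- The use of Braden's theorem in Lemma 4.1 is standard; compare [BY].
- The orthogonal decomposition in §4 goes back to Lusztig [L2]; see also [RR].

## 2. Preliminaries

For a $G$-variety $Y$, put $D_G(Y)=D^b_c([Y/G],\Lambda)$. Stalks, perversity and Verdier duality $\mathbb D$ refer to the underlying complex on $Y$. We ignore Tate twists, and we regard complexes on a closed subvariety as complexes on the ambient variety. In any bounded range of degrees, equivariant cohomology can be computed on varieties by approximating $BG$, so the usual Künneth formulas apply. Put $n=\dim G=\dim X$.

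### 2.1. Geometry

A cocharacter $\lambda$ of $G$ defines a parabolic subgroup $P_\lambda=L_\lambda U_\lambda$. It also defines a fixed scheme $X^0_\lambda$, an attractor $X^+_\lambda$ and a repeller $X^-_\lambda=X^+_{-\lambda}$. These schemes are smooth, and multiplication gives $X^\pm_\lambda\cong X^0_\lambda\times U_{\pm\lambda}$ [CGP, Proposition 2.1.8]. Let $q:X^+_\lambda\to X^0_\lambda$ be the projection.

Call $\lambda$ *relevant* if $\lambda\neq0$ and $X^0_\lambda\ne\emptyset$. In that case $X^0_\lambda$ is the set of elements of $X$ normalizing $P_\lambda$ and $L_\lambda$. Every pair $(P,L)$ occurring in the definition of cuspidality comes from a relevant $\lambda$ [L3, 1.17]. We often omit the subscript $\lambda$.

We use the following facts, due to Lusztig.

**(G1)** Fix an embedding $\tilde G\subset GL_m$. The closed set $Z$ of elements of $X$ with a given characteristic polynomial is a finite union of classes. Likewise $Z\cap X^0$ is a finite union of $L$-classes [L3, 1.15, 1.27]. Note that $Z\cap X^+=q^{-1}(Z\cap X^0)$.

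**(G2)** Outside finitely many classes, called *isolated*, every $y\in X$ satisfies $y\in X^0_\lambda$ and $Z_G(y_s)^\circ\subset L_\lambda$ for some relevant $\lambda$ [L3, §2]. Here $y_s$ is the semisimple part of $y$. Such a $y$ lies in the open subset
$$X^{\rm reg}_\lambda=\{y\in X^0_\lambda: 1-\operatorname{Ad}y\text{ is invertible on }\operatorname{Lie}G/\operatorname{Lie}L_\lambda\}.$$

**(G3)** For a class $C$ and $y\in X^0$, we have $2\dim(C\cap yU)\le\dim C-\dim L\cdot y$. See [L1, Proposition 1.2] and [L3, §4].

### 2.2. Restriction and induction

For relevant $\lambda$, consider
$$[X/G]\xleftarrow{\ \pi\ }[X^+/P]\xrightarrow{\ q\ }[X^0/P],$$
where $P$ acts on $X^0$ through $L$. The map $\pi$ comes from the proper map $G\times^PX^+\to X$, and $q$ is smooth. The functor $\operatorname{res}_\lambda=q_!\pi^*$ is left adjoint to $\operatorname{ind}_\lambda=\pi_*q^!$, and
$$(\operatorname{res}_\lambda F)_y=R\Gamma_c(yU,F).$$

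Call $F\in D_G(X)$ **strongly cuspidal** if $\operatorname{res}_\lambda F=0$ for all relevant $\lambda$.

Braden's theorem ([Br]; see [Ri] for étale coefficients) gives an isomorphism of underlying complexes
$$\mathbb D\operatorname{res}_\lambda F\cong\operatorname{res}_{-\lambda}\mathbb DF.\tag{2.1}$$

### 2.3. Localization

**Lemma 2.1.** *Let $(\mu,\Lambda)$ be $(\mathbb G_m,\mathbb K)$ or $(\mathbb Z/\ell,\mathbb F)$. Let $\mathcal M$ be an equivariant sheaf on a quasi-projective $\mu$-variety $Y$, and suppose that $\mu$ acts trivially on its stalks at fixed points. If $H^*_c(Y,\mathcal M)=0$, then $H^*_c(Y^\mu,\mathcal M)=0$.*

*Proof.* This is the usual localization argument. The equivariant compactly supported cohomology of $Y$ vanishes, and that of $Y\setminus Y^\mu$ is bounded. Hence that of $Y^\mu$ is bounded. The latter equals $H^*(B\mu)\otimes H_c^*(Y^\mu,\mathcal M)$, and $H^*(B\mu)$ is unbounded. ∎

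## 3. A duality formula

For $x\in X$, let $i_x$ be the inclusion of the point $x$, and let $a_x:G\to X$ be the map $g\mapsto gxg^{-1}$.

**Theorem 3.1.** *Let $\Lambda$ be $\mathbb K$, $\mathbb O$ or $\mathbb F$, and let $F\in D_G(X)$ be strongly cuspidal. For every $x\in X$,*
$$R\operatorname{Hom}_G(F,a_{x!}\Lambda)[2n]\cong R\operatorname{Hom}_\Lambda(i_x^!F,\Lambda).$$

Fix such an $F$. For a variety $S$ with trivial $G$-action and $Q\in D_G(X\times S)$, put
$$\mathsf H(Q)=r_*\mathcal Hom(F\boxtimes\Lambda_S,Q)\in D_c^+(S),\qquad r:[X/G]\times S\to S.$$
Let $\mathsf h(Q)\in D^b_c(S)$ be the analogous non-equivariant direct image along $X\times S\to S$. These functors have the following properties.

**(H1)** *If $\mathsf h(Q)=0$, then $\mathsf H(Q)=0$.* Indeed, $r$ factors through $BG\times S$. By smooth base change, the direct image on $BG\times S$ has underlying complex $\mathsf h(Q)$.

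**(H2)** *For $E\in D_G(X)$ and $N\in D^b_c(S)$, we have $\mathsf H(E\boxtimes N)\cong R\operatorname{Hom}_G(F,E)\otimes^LN$.* This is the Künneth formula.

**(H3)** *For relevant $\lambda$ and $N\in D_P(X^0\times S)$, we have $\mathsf H(\pi_*q^!N)=0$.* Here $\pi$ and $q$ are multiplied by $\mathrm{id}_S$. By adjunction, this complex is the direct image on $S$ of $\mathcal Hom(\operatorname{res}_\lambda F\boxtimes\Lambda_S,N)$, which is zero.

### 3.1. Compactifying the action

**Lemma 3.2.** *There are a complete variety $\overline G$, containing $G$ as a dense open subset, and a closed subscheme $\Gamma\subset\overline G\times X\times X$ with the following properties.*

1. *Over $G$, the scheme $\Gamma$ is the graph $\{(g,gsg^{-1},s)\}$.*
2. *The fibre of $\Gamma$ over each closed point of $\overline G\setminus G$ is a $G\times G$-translate of $X^-_\lambda\times_{X^0_\lambda}X^+_\lambda$ for some $\lambda\ne0$. It may be empty.*
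3. *The projection $\rho:\Gamma\to\overline G$ is smooth of relative dimension $n$.*

*Proof.* Take any compactification of $G$ and the closure of the graph. By the flattening theorem [RG, I.5.2.2], the strict transform of this closure becomes flat after a blow-up with centre outside $G$. This gives $\overline G$ and $\Gamma$ satisfying (1), with $\rho$ flat.

For a cocharacter $\lambda$, let $\Gamma_\lambda\subset\mathbb A^1\times X\times X$ be the closure of
$$\{(t,z,s):t\ne0,\ z=\lambda(t)\cdot s\},$$
where the dot denotes conjugation. It is flat over $\mathbb A^1$. We claim that its fibre at $0$ is the scheme $X^-\times_{X^0}X^+$.

Suppose that $f\in k[X]$ satisfies $f(\lambda(t)\cdot s)=t^wf(s)$. On $\Gamma_\lambda$ we then have
$$f(z)=t^wf(s)\quad\text{if }w\ge0,\qquad t^{-w}f(z)=f(s)\quad\text{if }w\le0.$$
At $t=0$ these equations define $X^-\times_{X^0}X^+$. So the fibre is a closed subscheme of this smooth scheme.

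Conversely, let $(u^-y,yu^+)$ be a point of $X^-\times_{X^0}X^+$, with $y\in X^0$ and $u^\pm\in U_{\pm\lambda}$. It is the limit at $t=0$ of $(\lambda(t)\cdot s_t,s_t)$, where $s_t=(\lambda(t)^{-1}\cdot u^-)\,y\,u^+$. So the fibre contains every point, and the claim follows.

Now let $b\in\overline G\setminus G$ be a closed point. Choose $\gamma:\operatorname{Spec}k[[t]]\to\overline G$ sending the closed point to $b$ and the generic point into $G$. By the Cartan decomposition,
$$\gamma=g_1\lambda(t)g_2^{-1},\qquad g_1,g_2\in G(k[[t]]).$$
We have $\lambda\ne0$ because $b\notin G$.

The pullback $\gamma^*\Gamma$ and the $(g_1,g_2)$-translate of $\Gamma_\lambda\times_{\mathbb A^1}\operatorname{Spec}k[[t]]$ are closed subschemes of $(X\times X)_{k[[t]]}$. Both are flat over $k[[t]]$, and they have the same generic fibre. Hence they coincide, which proves (2).

Thus $\rho$ is flat, and its nonempty closed fibres are smooth of dimension $n$. This proves (3). ∎

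Take $S=X$, with trivial $G$-action, and define
$$\alpha:G\times S\to X\times S,\qquad\alpha(g,s)=(gsg^{-1},s).$$
This map is equivariant when $G$ acts on the source by left translation on the first factor.

**Lemma 3.3.** *The map $\mathsf H(\alpha_!\Lambda)\to\mathsf H(\alpha_*\Lambda)$ is an isomorphism.*

*Proof.* Let $Q$ be the cone of $\alpha_!\Lambda\to\alpha_*\Lambda$. By (H1) it suffices to prove $\mathsf h(Q)=0$, so we may forget equivariance.

Let $\bar\alpha=(p_1,p_2):\Gamma\to X\times S$ be the projection. It is proper and extends $\alpha$. Let $\iota:G\to\overline G$ be the inclusion, and let $M$ be the cone of $\iota_!\Lambda\to\iota_*\Lambda$. The complex $M$ is supported on the closed set $\overline G\setminus G$.

Since $\rho$ is smooth, base change gives
$$Q\cong\bar\alpha_*\rho^*M\cong\bar\alpha_*\rho^!M[-2n].$$
For every $N\in D^b_c(S)$, adjunction now gives
$$\operatorname{Hom}(N,\mathsf h(Q))=\operatorname{Hom}\bigl(\rho_!(p_1^*F\otimes^L p_2^*N),M[-2n]\bigr).\tag{3.1}$$

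Let $b$ be a closed point of $\overline G\setminus G$. By Lemma 3.2(2), each nonempty fibre of $p_2:\Gamma_b\to S$ is a conjugate of a coset $yU_{-\lambda}$, with $\lambda$ relevant and $y\in X^0_\lambda$. The compactly supported cohomology of $F$ on such a fibre vanishes. The projection formula gives
$$R\Gamma_c(\Gamma_b,p_1^*F\otimes^L p_2^*N)=0.$$
Thus $\rho_!(p_1^*F\otimes^L p_2^*N)$ restricts to zero on $\overline G\setminus G$, and (3.1) vanishes. Taking $N=\mathsf h(Q)$ shows that $\mathsf h(Q)=0$. ∎

### 3.2. Base change

**Lemma 3.4.** *For relevant $\lambda$, the conjugation map $e_\lambda:G\times^LX^{\rm reg}\to X$ is étale. Its source is identified with the open subset $G\times^Pq^{-1}(X^{\rm reg})$ of $G\times^PX^+$.*

*Proof.* The source is smooth of dimension $n$. At $(1,y)$ the image of the differential is $(1-\operatorname{Ad}y)\operatorname{Lie}G+\operatorname{Lie}L=\operatorname{Lie}G$. So $e_\lambda$ is étale.

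The same computation shows that the map
$$U\times X^{\rm reg}\to q^{-1}(X^{\rm reg}),\qquad(u,y)\mapsto uyu^{-1},$$
is étale. For $y\in X^{\rm reg}$, the $U$-orbit of $y$ is therefore open in $yU$. It is also closed, being an orbit of a unipotent group on an affine variety. So it equals $yU$.

The stabilizer of $y$ in $U$ is finite and is normalized by the connected group $\lambda(\mathbb G_m)$. It is therefore centralized by $\lambda$, and so it is trivial. Thus the displayed étale map is bijective, hence an isomorphism. This gives the second assertion. ∎

**Lemma 3.5.** *For any variety $S$, any closed point $s\in S$ and any $Q\in D_G(X\times S)$, the natural map*
$$\mathsf H(Q)_s\to R\operatorname{Hom}_G(F,Q|_{X\times\{s\}})$$
*is an isomorphism.*

*Proof.* Let $v$ be the inclusion of $X\times(S\setminus\{s\})$ in $X\times S$. We must show that the triangulated functor $T(Q)=\mathsf H(v_!v^*Q)_s$ is zero. In this proof, "sheaf" means an equivariant constructible sheaf placed in degree $0$.

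*Step 1: two kinds of sheaves killed by $T$.* By (H2), $T$ kills every external product $E\boxtimes N$.

It also kills $(e_\lambda\times\mathrm{id})_!N$ for every sheaf $N$ on $(G\times^LX^{\rm reg})\times S$. To see this, view $N$ as an $L$-equivariant sheaf on $X^{\rm reg}\times S$, and let $N'$ be its extension by zero to $X^0\times S$. Lemma 3.4 gives
$$(e_\lambda\times\mathrm{id})_!N\cong\pi_*q^*N'.$$
Objects of this form are preserved by $v_!v^*$. They are killed by $\mathsf H$, by (H3) and the smoothness of $q$.

*Step 2: a stratification.* There is a finite filtration of $X$ by closed $G$-stable subsets in which each successive difference $\Sigma$ is of one of two types:

- (a) $\Sigma$ is a single class;
- (b) some $e_\lambda$ is finite and surjective over $\Sigma$.

We use noetherian induction. A nonempty closed $G$-stable set contains a nonempty, irreducible, relatively open $G$-stable subset $Y$. If $Y$ consists of isolated elements, it contains an open class.

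Otherwise, by (G2), $Y$ meets the image of some $e_\lambda$. The étale map $e_\lambda^{-1}(Y)\to Y$ is then finite and surjective over a dense open subset. The largest such subset is $G$-stable, and we take it as $\Sigma$.

*Step 3: embedding.* Every sheaf on $X\times S$ has a finite filtration whose quotients are extensions by zero from the sets $\Sigma\times S$. We claim that each such quotient $Q$ embeds in a sheaf $I$ with $T(I)=0$.

In case (a), choose $z\in\Sigma$. Then $Q$ corresponds to a sheaf $N$ on $S$ with an action of the finite group $A(z)$. The embedding of a module in its coinduced module gives $Q\hookrightarrow E\boxtimes N$. Here $E$ is the extension by zero of the local system on $\Sigma$ given by the regular representation $\Lambda[A(z)]$.

In case (b), take $I=(e_\lambda\times\mathrm{id})_!(e_\lambda\times\mathrm{id})^*Q$. This sheaf vanishes outside $\Sigma\times S$. Over $\Sigma\times S$ the map $e_\lambda\times\mathrm{id}$ is finite and surjective, so the adjunction unit gives $Q\hookrightarrow I$.

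*Step 4: dimension shifting.* Since $F$ is bounded, there is an integer $c$ such that $T(Q)\in D^{\ge c}$ for all sheaves $Q$.

Let $c$ be any integer with this property. For $Q\subset I$ as in Step 3,
$$T(Q)\cong T(I/Q)[-1]\in D^{\ge c+1}.$$
Taking extensions, we see that $c+1$ has the same property. Hence $T$ kills all sheaves, and therefore all bounded complexes. ∎

### 3.3. Proof of Theorem 3.1

Take $S=X$. On quotient stacks, $\alpha$ is the section of $r:[X/G]\times S\to S$ whose first component is the quotient map $X\to[X/G]$. Adjunction therefore gives
$$\mathsf H(\alpha_*\Lambda)\cong\mathcal Hom(F,\Lambda_X)\cong\mathbb DF[-2n].$$
The stalk of this complex at $x$ is $R\operatorname{Hom}_\Lambda(i_x^!F,\Lambda)[-2n]$.

On the other hand, $(\alpha_!\Lambda)|_{X\times\{x\}}=a_{x!}\Lambda$. So Lemma 3.5 gives
$$\mathsf H(\alpha_!\Lambda)_x\cong R\operatorname{Hom}_G(F,a_{x!}\Lambda).$$
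Lemma 3.3 identifies the two stalks. ∎

**Corollary 3.6.** *Let $\mathcal L$ be a $\Lambda$-local system on a class $C$. If $j_!\mathcal L$ is strongly cuspidal, then $\mathcal L$ is clean.*

*Proof.* Let $z\in\overline C\setminus C$. The complex $a_{z!}\Lambda$ is supported on $\overline C\setminus C$, so $R\operatorname{Hom}_G(j_!\mathcal L,a_{z!}\Lambda)=0$. By Theorem 3.1, $i_z^!j_!\mathcal L=0$.

Hence the $!$-restriction of $j_!\mathcal L$ to $\overline C\setminus C$ vanishes. This says that $j_!\mathcal L\to j_*\mathcal L$ is an isomorphism. ∎

## 4. Coefficients of characteristic zero

Fix a class $C$ of dimension $d$. Let $Z\supset\overline C$ be the set from (G1) that contains it.

**Lemma 4.1.** *If $\Lambda$ is a field, then $\operatorname{res}_\lambda:D_G(Z)\to D_P(Z\cap X^0)$ and $\operatorname{ind}_\lambda:D_P(Z\cap X^0)\to D_G(Z)$ are t-exact for the perverse t-structures.*

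*Proof.* Let $F\in{}^pD^{\le0}$. On each class $C'\subset Z$, its cohomology sheaves lie in degrees at most $-\dim C'$. By (G3), $R\Gamma_c(C'\cap yU,F)$ lies in degrees at most $-\dim L\cdot y$. There are finitely many classes in $Z$ and in $Z\cap X^0$, so $\operatorname{res}_\lambda$ is right t-exact. By (2.1) it is also left t-exact.

Its right adjoint $\operatorname{ind}_\lambda$ is therefore left t-exact. This functor commutes with $\mathbb D$, because $\pi$ is proper, $q^!=q^*[2\dim U]$, and $\dim G/P=\dim U$. So it is t-exact. ∎

**Proof of Theorem A(1).** Let $\Lambda=\mathbb K$. Let $\mathcal C\subset D_G(Z)$ be the triangulated subcategory generated by the strongly cuspidal simple perverse sheaves. Let $\mathcal E$ be the one generated by the other simple perverse sheaves. Both are stable under $\mathbb D$, by (2.1).

Suppose that $N$ is simple perverse and $\operatorname{res}_\lambda N\ne0$. A simple quotient $N'$ of $\operatorname{res}_\lambda N$ gives a nonzero map $N\to\operatorname{ind}_\lambda N'$. The sheaf $N'$ is the intersection complex of a local system with finite monodromy. By Lemma 4.1 and the decomposition theorem [BBD], $\operatorname{ind}_\lambda N'$ is a semisimple perverse sheaf. So $N$ is a direct summand of it.

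Adjunction now gives $\operatorname{Hom}(\mathcal C,\mathcal E)=0$, and duality gives $\operatorname{Hom}(\mathcal E,\mathcal C)=0$. Hence
$$D_G(Z)=\mathcal C\oplus\mathcal E.$$

Let $\mathcal L$ be cuspidal; we may assume that it is irreducible. By (G3) and the definition of cuspidality, $\operatorname{res}_\lambda(j_!\mathcal L[d])\in{}^pD^{\le-1}$. By Lemma 4.1, $\operatorname{res}_\lambda$ kills ${}^pH^0(j_!\mathcal L[d])$ and its quotient $j_{!*}(\mathcal L[d])$. Thus $j_{!*}(\mathcal L[d])\in\mathcal C$.

The object $j_!\mathcal L[d]$ is indecomposable, and it has a nonzero map to $j_{!*}(\mathcal L[d])$. It therefore lies in $\mathcal C$, so it is strongly cuspidal. Corollary 3.6 shows that $\mathcal L$ is clean. ∎

We also recover the following fact of Lusztig's.

**Lemma 4.2.** *If the class $C$ of $x$ carries a nonzero cuspidal $\mathbb K$-local system $\mathcal L$, then $G_x^\circ$ is unipotent.*

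*Proof.* Otherwise $x\in X^0_\lambda$ for some $\lambda\ne0$. We have just shown that $H^*_c(C\cap xU,\mathcal L)=0$. The only fixed point of $\lambda$ on $C\cap xU$ is $x$. Lemma 2.1 gives $\mathcal L_x=0$, a contradiction. ∎

## 5. Integral and modular coefficients

**Lemma 5.1.** *Let $\mathcal L$ be a torsion-free $\mathbb O$-local system on $C$ with $\mathcal L_{\mathbb K}$ cuspidal. Then $F=j_{!*}(\mathcal L[d])$ is strongly cuspidal.*

*Proof.* Multiplication by $\varpi$ is a monomorphism of the perverse sheaf $F$, since $F\subset{}^pH^0(j_*\mathcal L[d])$. Hence $F\otimes^L\mathbb F$ is perverse.

Put $N=\operatorname{res}_\lambda F$. By §4, $N\otimes\mathbb K=0$ and $N\otimes^L\mathbb F$ is perverse. Suppose that $N\neq0$, and choose $y$ in an $L$-class that is open in the support of $N$.

The stalk $N_y$ is a nonzero bounded complex with cohomology of finite length. So $N_y\otimes^L\mathbb F$ has cohomology in at least two degrees. Perversity allows only the degree $-\dim L\cdot y$, a contradiction. ∎

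The next lemma is an instance of Venkov's finite generation argument.

**Lemma 5.2.** *Let $N,J\in D_G(X,\mathbb O)$, and suppose that $\operatorname{Hom}^i_G(J,J)=0$ for $i>0$. Then $\bigoplus_i\operatorname{Hom}^i_G(N,J)$ is a finitely generated $\mathbb O$-module.*

*Proof.* The embedding $G\subset GL_m$ gives a representable morphism of finite type $f:[X/G]\to BGL_m$. The complex $f_*\mathcal Hom(N,J)$ is bounded, and its cohomology sheaves are constant and finitely generated. Its total cohomology $\operatorname{Hom}^*_G(N,J)$ is therefore finitely generated over the noetherian ring
$$H^*(BGL_m,\mathbb O)=\mathbb O[c_1,\dots,c_m].$$
Each $c_i$ acts by composition with a morphism $J\to J[2i]$, and this morphism is zero by hypothesis. ∎

**Proof of Theorem A(2).** We may assume $\mathcal L\ne0$. Put $A=A(x)$ and $V=\mathcal L_x$. In $D_G(\overline C,\mathbb O)$, put
$$J_!=j_!\mathcal L[d],\qquad F=j_{!*}(\mathcal L[d]),\qquad J_*=j_*\mathcal L[d],$$
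and form a triangle
$$J_!\to J_*\to B\to J_![1].$$
By part (1), $B\otimes\mathbb K=0$, and $J_!\to F$ becomes an isomorphism over $\mathbb K$.

By Lemma 4.2, $G_x^\circ$ is unipotent. Since $V$ is projective,
$$R\operatorname{Hom}_G(\mathcal L,\mathcal L)=R\operatorname{Hom}_{\mathbb O[A]}(V,V)=\operatorname{End}_{\mathbb O[A]}(V)\tag{5.1}$$
is concentrated in degree $0$.

*Step 1: $\operatorname{Hom}^i_G(F,B)=0$ for $i\ne0$.*

Let $\mathcal R$ be the local system on $C$ given by the regular representation $\mathbb O[A]$. The variety $G_x^\circ$ is an affine space of dimension $n-d$, so
$$a_{x!}\mathbb O\cong j_!\mathcal R[-2(n-d)].$$
Also $i_x^!F\cong V[-d]$. By Lemma 5.1 we may apply Theorem 3.1 to $F$. It gives
$$R\operatorname{Hom}_G(F,j_!\mathcal R[d])\cong\operatorname{Hom}_{\mathbb O}(V,\mathbb O).$$
Since $V$ is projective, $\mathcal L$ is a direct summand of a finite sum of copies of $\mathcal R$. So $R\operatorname{Hom}_G(F,J_!)$ is a free $\mathbb O$-module placed in degree $0$.

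By adjunction and (5.1), $R\operatorname{Hom}_G(F,J_*)$ is also concentrated in degree $0$. Thus $\operatorname{Hom}^i_G(F,B)=0$ for $i\ne-1,0$. The group in degree $-1$ is torsion and embeds in the free module $\operatorname{Hom}_G(F,J_!)$, so it vanishes too.

*Step 2: an Euler characteristic.*

The functors $j_!$ and $j_*$ are fully faithful. By (5.1), Lemma 5.2 therefore applies to both $J_!$ and $J_*$. For every $N\in D_G(\overline C,\mathbb O)$, the module $\bigoplus_i\operatorname{Hom}^i_G(N,B)$ is thus finitely generated. It is also torsion, so it has finite length. Hence
$$\chi(N)=\sum_i(-1)^i\operatorname{length}_{\mathbb O}\operatorname{Hom}^i_G(N,B)$$
is defined, and it is additive in distinguished triangles.

We claim that $\chi(N)=0$ whenever $N\otimes\mathbb K=0$. Since $\overline C$ has finitely many classes, additivity reduces us to the case where $N$ is the extension by zero of a local system on the class of a point $z$, given by an $\mathbb F[A(z)]$-module.

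The decomposition map of a finite group is surjective [Se, §16.1, Theorem 33]. So the class of this module in the Grothendieck group is an integer combination of classes $[M/\varpi M]$, where the $M$ are $\mathbb O[A(z)]$-lattices. The exact sequence
$$0\to M\xrightarrow{\ \varpi\ }M\to M/\varpi M\to0$$
shows that each of these contributes zero to $\chi$. This proves the claim.

*Step 3: conclusion.*

Apply the claim to the cone of $J_!\to F$. It gives $\chi(F)=\chi(J_!)$. Since $j^*B=0$, we have $\chi(J_!)=0$. By Step 1, $\chi(F)$ is the length of $\operatorname{Hom}_G(F,B)$. Hence
$$\operatorname{Hom}_G(F,B)=0.$$

The canonical map $F\to J_*$ therefore lifts to a map $F\to J_!$. The composite $J_!\to F\to J_!$ is the identity on $C$, so it is the identity. Thus $J_!$ is a direct summand of $F$, and it is strongly cuspidal by Lemma 5.1. By Corollary 3.6, $\mathcal L$ is clean.

Finally, $j_!$ and $j_*$ commute with $\otimes^L\mathbb F$, so $\mathcal L_{\mathbb F}$ is clean. ∎

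**Proof of Theorem A(3).** A projective $\mathbb F[A(x)]$-module lifts to a projective $\mathbb O[A(x)]$-module. So the given local system is $\mathcal L_{\mathbb F}$ for some $\mathbb O$-local system $\mathcal L$ with projective stalk.

Put $\delta=\dim C-\dim L\cdot y$. By (G3), compactly supported cohomology on $C\cap yU$ vanishes above degree $\delta$. Therefore
$$H_c^\delta(C\cap yU,\mathcal L)\otimes\mathbb F=H_c^\delta(C\cap yU,\mathcal L_{\mathbb F})=0.$$
By Nakayama's lemma $\mathcal L$ is cuspidal, and hence so is $\mathcal L_{\mathbb K}$. Now apply part (2). ∎

**Proof of Corollary B.** Dividing a complex connected reductive group by its connected centre changes neither the nilpotent cone nor the component groups of stabilizers. So we may assume that the group is semisimple.

The exponential map is an equivariant isomorphism from the nilpotent cone to the unipotent variety. For nilpotent $e\in\operatorname{Lie}L$, it carries $e+\operatorname{Lie}U$ onto $\exp(e)U$. Hence it matches the cuspidal pairs over $\mathbb K$ on the two sides.

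A rather good prime divides the order of no component group of a nilpotent stabilizer [AHJR, Lemma 2.1]. So Theorem A(2) applies to any equivariant lattice in a cuspidal local system, and the reduction of that lattice is clean. The comparison theorem transfers this from the étale to the classical topology. ∎

A rather good prime for $G$ is rather good for all its Levi subgroups. So the conditional statements of [AHJR, Theorem 1.6] now hold for every rather good $\ell$:

- The supercuspidal pairs modulo $\ell$ are exactly the reductions of the cuspidal pairs in characteristic zero.
- The equivariant derived category of the nilpotent cone has an orthogonal decomposition indexed by the supercuspidal data.

## 6. Sharpness: proof of Theorem C

By Nakayama's lemma applied to the stalks of $j_*\mathcal L$, cleanness of $\mathcal L$ is equivalent to cleanness of $\mathcal L_{\mathbb F}$. Both hold if $\ell\nmid|A(x)|$, by Theorem A(2).

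Now assume that $\mathcal L$ is clean and that $\ell$ divides $|A(x)|$. We derive a contradiction. We may enlarge $\mathbb K$ freely.

### 6.1. Reduction to unipotent classes in almost simple groups

Write $x=su$ for the Jordan decomposition, and put $H=Z_G(s)$. The group $H$ is connected because $G$ is simply connected. It is semisimple by Lemma 4.2. Let $C'$ be the $H$-class of $u$.

We have $G_x=H_u$ and $\overline C\cong G\times^Hs\overline{C'}$. So the restriction of $\mathcal L$ to $sC'\cong C'$ is clean. Over $\mathbb K$ it is cuspidal for $H$ [L1, 2.10].

Let $\prod H_i\to H$ be the simply connected cover, with each $H_i$ almost simple. It induces a universal homeomorphism of unipotent varieties. This identifies $C'$ with a product $\prod C_i$ of classes of elements $u_i$, and gives a surjection $\prod A_{H_i}(u_i)\to A_H(u)$.

Restrict to one factor $C_i$, holding the other coordinates fixed. This preserves cuspidality, as one sees by using cocharacters of $H_i$. It preserves cleanness, by equivariance under the other factors and smooth base change. Choose $i$ such that $\ell$ divides $|A_{H_i}(u_i)|$.

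We may thus assume that $G$ is almost simple and simply connected, that $x=u$ is unipotent, and that $\mathcal L_{\mathbb K}$ is a multiple of one absolutely irreducible cuspidal local system. Put $A=A(u)$.

### 6.2. Types $B$, $C$, $D$

Here $A$ is a 2-group, so $\ell=2$ and $\mathcal L_{\mathbb F}$ contains a nonzero constant subsheaf. Hence $\mathcal H^0(j_*\mathcal L_{\mathbb F})$ has nonzero stalk at $1\in\overline C$. But $1\notin C$, by Lemma 4.2. This contradicts cleanness.

### 6.3. Type $A$ and the exceptional types

We use the classification of unipotent cuspidal pairs [L1, Sp]. For exceptional groups in bad characteristic it is tabulated in [Os, §2.2]. In the types under consideration, every irreducible cuspidal local system on a unipotent class is given by a linear character $\phi$ of $A$, and one of the following holds.

- (i) $A$ is cyclic and $\phi$ is faithful. For $SL_m$ this is the only case, and $|A|=m$.
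- (ii) $A$ is not cyclic, $\phi$ has order 2, and $G$ has type $G_2$, $F_4$, $E_7$ or $E_8$.

In particular, the class determines the order of $\phi$.

Since $A$ acts on $\mathcal L_u$ by scalars, we may assume that $\mathcal L$ has rank one. By cleanness and Lemma 5.1, $j_!\mathcal L_{\mathbb F}$ is strongly cuspidal.

Suppose first that $\ell$ divides the order of $\phi$. The prime-to-$\ell$ part $\phi'$ of $\phi$ has the same reduction modulo $\varpi$. By Nakayama's lemma, $\phi'$ also defines a cuspidal local system on $C$. Its order is smaller than that of $\phi$, a contradiction.

It remains to treat case (ii) with $\ell$ odd. Choose $g\in G_u$ whose image in $A$ has order $\ell$. Since $G_u^\circ$ is unipotent and $\ell\ne p$, the semisimple part $t$ of $g$ has order $\ell$. It is not central, because $|Z(G)|\le2$.

The group $H=Z_G(t)$ is connected and contains $u$. It is semisimple by Lemma 4.2. By Borel–de Siebenthal theory, its Dynkin diagram is obtained from the extended diagram of $G$ by deleting a node with label $\ell$. The possible types are
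$$A_2,\qquad A_2A_2,\qquad A_5A_2,\qquad A_8,\qquad E_6A_2,\qquad A_4A_4.$$
Each has a factor $A_{m-1}$ with $m\ge3$.

Every $H$-orbit in $(G/G_u)^t$ is open, because taking $t$-invariants of tangent spaces is exact. Hence the $H$-class $C'$ of $u$ is open and closed in $C^t=C\cap H$.

Let $\lambda\ne0$ be a cocharacter of $H$, and let $y\in H\cap L_\lambda$. The group $\langle t\rangle$ acts on $C\cap yU_\lambda$. At fixed points it acts trivially on the stalks of $\mathcal L_{\mathbb F}$, since these have dimension one in characteristic $\ell$. Lemma 2.1 gives
$$H_c^*\bigl(C'\cap y(U_\lambda\cap H),\mathcal L_{\mathbb F}\bigr)=0.$$

By Nakayama's lemma, $\mathcal L_{\mathbb K}|_{C'}$ is cuspidal for $H$. Restrict it, as in §6.1, to a factor $SL_m$ with $m\ge3$. We obtain a cuspidal local system on a unipotent class of $SL_m$ whose character has order at most 2. This contradicts (i), and Theorem C is proved. ∎

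## References

[AC] P. Achar, T. Chatterjee, *Equivariant sheaves for classical groups acting on Grassmannians*, arXiv:2411.03158.

[AHJR] P. Achar, A. Henderson, D. Juteau, S. Riche, *Constructible sheaves on nilpotent cones in rather good characteristic*, Selecta Math. 23 (2017); arXiv:1507.06581.

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).

[BY] R. Bezrukavnikov, A. Yom Din, *On parabolic restriction of perverse sheaves*, Publ. RIMS 57 (2021).

[CGP] B. Conrad, O. Gabber, G. Prasad, *Pseudo-reductive groups*, 2nd ed., Cambridge University Press, 2015.

[DG] V. Drinfeld, D. Gaitsgory, *On a theorem of Braden*, Transform. Groups 19 (2014).

[GY] D. Gaitsgory, A. Yom Din, *An analog of the Deligne–Lusztig duality for $(\mathfrak g,K)$-modules*, Adv. Math. 333 (2018).

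[L1] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984), 205–272.

[L2] G. Lusztig, *Character sheaves I–V*, Adv. Math. 56, 57 (1985); 59, 61 (1986).

[L3] G. Lusztig, *Character sheaves on disconnected groups, I*, Represent. Theory 7 (2003), 374–403.

[L4] G. Lusztig, *Character sheaves on disconnected groups, X*, arXiv:0807.2618.

[L5] G. Lusztig, *On the cleanness of cuspidal character sheaves*, Moscow Math. J. 12 (2012), 621–631.

[Os] V. Ostrik, *A remark on cuspidal local systems*, arXiv:math/0312195.

[RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).

[Ri] T. Richarz, *Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles*, J. Algebraic Geom. 28 (2019).

[RR] L. Rider, A. Russell, *Perverse sheaves on the nilpotent cone and Lusztig's generalized Springer correspondence*, arXiv:1409.7132.

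[Se] J.-P. Serre, *Linear representations of finite groups*, Springer, 1977.

[Sh] T. Shoji, *Character sheaves and almost characters of reductive groups, I, II*, Adv. Math. 111 (1995).

[Sp] N. Spaltenstein, *On the generalized Springer correspondence for exceptional groups*, Adv. Stud. Pure Math. 6 (1985).

[Y] A. Yom Din, *On the Deligne–Lusztig involution for character sheaves*, Selecta Math. 25 (2019).
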